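\documentclass[10pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Sk}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
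\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title{Integer torsion in Kauffman bracket skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Kauffman bracket skein module of a $3$-manifold need not be torsion-free as an abelian group. For every $N\ge 2$, we construct a hyperbolic knot exterior in $S^3$ and a closed hyperbolic integral homology sphere whose skein modules contain an infinite direct sum of copies of $\Z[A^{\pm1}]/(N,A+1)$. These elements come from components of the $\SL_2$-character scheme over $\Z$ which lie in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected oriented $3$-manifold. Its \emph{Kauffman bracket skein module} $\Sk(M)$, introduced by Przytycki and Turaev, is the $\Z[A^{\pm1}]$-module spanned by the isotopy classes of framed links in $M$, modulo the relations
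$$ L_\times = A\,L_0+A^{-1}L_\infty, \qquad L\sqcup\bigcirc=-(A^2+A^{-2})\,L. $$
It is free when $M$ is a thickened surface \cite{Prz99}. When $M$ is closed, it becomes finite-dimensional over $\Q(A)$ by a theorem of Gunningham, Jordan and Safronov \cite{GJS23}. Its torsion is much less understood, and is one of the subjects of Przytycki's questions in Kirby's list \cite[Problem 1.92]{Kir97}.

Hoste and Przytycki \cite{HP95} found summands $\Z[A^{\pm1}]/(1-A^{2i+4})$ in $\Sk(S^1\times S^2)$, and Przytycki \cite{Prz99} obtained torsion from essential spheres and tori. More recently, Belletti and Detcherry \cite{BD24} gave criteria in terms of complex character varieties, which apply to some closed hyperbolic manifolds. These results concern torsion with respect to polynomials in $A$. They leave open whether a nonzero skein can be killed by a nonzero \emph{integer}, or equivalently whether the map $\Sk(M)\to\Sk(M)\otimes\Q$ can fail to be injective. As far as we know, no such skein has been found in any $3$-manifold. Note that no linear invariant with values in a field of characteristic zero could detect one.

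Our purpose is to show that such skeins exist, that they have every possible order, and that they already occur for knots and for homology spheres.

\begin{maintheorem}[Theorem \ref{main}]\label{A}
Let $N\ge2$ be an integer. There is a hyperbolic knot exterior $M\subset S^3$, and also a closed hyperbolic integral homology sphere $M$, such that $\Sk(M)$ has a submodule isomorphic to
$$ \bigoplus_{i=1}^{\infty}\ \Z[A^{\pm1}]/(N,A+1). $$
\end{maintheorem}

By work of Bullock \cite{Bul97} and Przytycki--Sikora \cite{PS00}, the quotient $\Sk(M)/(A+1)$ is the universal ring of $\SL_2$-traces of $\pi_1(M)$. Its points with values in an arbitrary ring are $2$-dimensional determinant laws in the sense of Chenevier \cite{Che14}, so its completions at irreducible characters modulo $p$ are deformation rings. However, integer torsion in this quotient does not imply integer torsion in $\Sk(M)$, as the torsion-free module $(p,A+1)\subset\Z[A^{\pm1}]$ shows. The main step of the proof is to bridge this gap. To state it, we put $W=W(\overline\F_p)$ and $B=(W/p^k)[[u_1,u_2]]$ with $k\ge3$.

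\begin{definition*}[Definition \ref{vertical}]
A residually irreducible representation $\rho\colon\pi\to\SL_2(B)$, with deformation ring $R_\pi$, is \emph{vertical} if the map $R_\pi\to B$ is surjective and sends some element of $p$-power order outside $pB$.
\end{definition*}

\begin{maintheorem}[Theorem \ref{criterion}]\label{B}
Let $M$ be closed or a knot exterior in $S^3$. Suppose that $\pi_1(M)$ has a vertical representation whose deformation ring has a presentation over $W$ with at least seven more generators than relations. Then $\Sk(M)$ contains an infinite direct sum of copies of $\Z[A^{\pm1}]/(p^{k-2},A+1)$.
\end{maintheorem}

The proof uses a connecting homomorphism attached to a Heegaard splitting. The idea of studying $(A+1)$-torsion through the homological algebra of such a splitting is due to McLendon \cite{McL06}. The product rule for this homomorphism is an integral form of the Batalin--Vilkovisky identity for Lagrangian intersections (see \cite{BF09} and \cite{BG10}). Our observation is that, along a component in characteristic $p$, the source of the homomorphism is killed by a power of $p$, while the product rule forces its image to be nonzero.

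It remains to find vertical representations. Character varieties with extra components in characteristic $p$ were exhibited by Paoluzzi and Porti \cite{PP20} for orbifolds associated with Montesinos knots. We need them for manifolds, and modulo arbitrary prime powers.

\begin{maintheorem}[Theorem \ref{existence}]\label{C}
For every $N\ge2$ and $k\ge3$, there is a knot in $S^3$ whose group has a vertical representation for each prime $p$ dividing $N$.
\end{maintheorem}

The knot is obtained from a cable of a torus knot by twisting along a circle whose holonomy is trivial modulo $p^k$. This leaves the deformation ring unchanged modulo $p^k$, but lowers its dimension. We then enlarge the knot so that Theorem \ref{B} applies, and make the examples hyperbolic with Kawauchi's imitation theory \cite{Kaw89a,Kaw89b}.

\noindent\textbf{Organization of the paper.} Section \ref{secdef} collects what we need about trace rings and deformation rings. In Section \ref{sectors}, we construct the connecting homomorphism and prove Theorem \ref{B}. Section \ref{secvert}, which does not involve skein modules, contains the proof of Theorem \ref{C}. The two are combined in Section \ref{sechyp}.

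\noindent\textbf{Notation.} Manifolds are compact, connected and oriented. We use the following conventions.
\begin{enumerate}
\item $\hbar=A+1$.
\item $p$ is a prime, $k\ge3$ is an integer, $\F=\overline\F_p$, and $W$ is the ring of Witt vectors of $\F$.
\item $\mathcal C$ is the category of complete Noetherian local $W$-algebras with residue field $\F$.
\item $B=(W/p^k)[[u_1,u_2]]$, and $\Lambda$ is the localization of $B$ at the prime ideal $pB$. Thus $\Lambda$ is the quotient by $p^k$ of a discrete valuation ring with uniformizer $p$.
\item For a knot $K$ in a homology sphere, $E(K)$ is its exterior, $\pi_K=\pi_1(E(K))$, and $\mu_K,\lambda_K$ are its meridian and preferred longitude.
\end{enumerate}

\section{Trace rings and deformation rings}\label{secdef}

\subsection{Trace rings}
Let $\pi$ be a finitely generated group. Its \emph{trace ring} $\cO(\pi)$ is the commutative ring with generators $t_\gamma$, for $\gamma\in\pi$, and relations
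$$ t_1=2,\qquad t_{\gamma\delta}=t_{\delta\gamma},\qquad t_\gamma t_\delta=t_{\gamma\delta}+t_{\gamma^{-1}\delta}. $$
It is a finitely generated ring. If $\Gamma\subset\pi$ is a normal subgroup, then $\cO(\pi/\Gamma)$ is the quotient of $\cO(\pi)$ by the elements $t_{\gamma\delta}-t_\gamma$ with $\delta\in\Gamma$. By \cite[Theorem 2.8]{PS00}, there is an isomorphism
\begin{equation}\label{classical}
\Sk(M)/\hbar\Sk(M)\cong\cO(\pi_1(M))
\end{equation}
which sends a link with components $\gamma_1,\dots,\gamma_m$ to $\prod_i(-t_{\gamma_i})$.

\subsection{Deformation rings}
Fix an irreducible representation $\bar\rho\colon\pi\to\SL_2(\F)$. Let $R_\pi\in\mathcal C$ be the completion of $\cO(\pi)\otimes W$ at the maximal ideal defined by $\tr\bar\rho$. It is flat over $\cO(\pi)$. A \emph{deformation} of $\bar\rho$ to $C\in\mathcal C$ is a lift $\pi\to\SL_2(C)$, taken up to conjugation by the kernel of $\GL_2(C)\to\GL_2(\F)$.

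\begin{lemma}\label{defring}
The ring $R_\pi$ represents the functor of deformations of $\bar\rho$. Moreover:
\begin{enumerate}
\item If $\pi$ is free of rank $n$, then $R_\pi$ is a power series ring over $W$ in $3n-3$ variables.
\item If $\pi'\to\pi$ is surjective with perfect kernel, then $R_{\pi'}\to R_\pi$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Lemma 1.9]{Che14}, a homomorphism $\cO(\pi)\to C$ is the same as a $2$-dimensional determinant law on $C[\pi]$ which takes the value $1$ on $\pi$. If it lifts the law of $\bar\rho$, then its Cayley--Hamilton quotient is $M_2(C)$ with the usual determinant \cite[Theorem 2.22 (i)]{Che14}. So it comes from a representation. This representation is unique up to conjugation, because every $C$-algebra endomorphism of $M_2(C)$ is inner. Together with Schur's lemma, this gives the first assertion.

For a free group the functor is unobstructed, and its tangent space is the cokernel of the injective coboundary map $\fgl_2(\F)/\F\to\fsl_2(\F)^n$. This proves (1). For (2), note that the kernel of $\SL_2(C)\to\SL_2(\F)$ is pro-nilpotent, so it has no nontrivial perfect subgroup.
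\end{proof}

For $R=W[[y_1,\dots,y_n]]/I$ in $\mathcal C$, we define the \emph{deficiency}
$$\df(R)=n-\dim_\F I/\fm I,$$
where $\fm=(p,y_1,\dots,y_n)$. It does not depend on the presentation. Indeed, two systems of generators of $R$ are contained in a third, and adjoining a redundant generator adds exactly one minimal relation. Adjoining $m$ variables and $m'$ relations to $R$ gives a ring of deficiency at least $\df(R)+m-m'$.

\begin{definition}\label{vertical}
A representation $\rho\colon\pi\to\SL_2(B)$ is \emph{vertical} if
\begin{enumerate}
\item its reduction $\bar\rho\colon\pi\to\SL_2(\F)$ is irreducible,
\item the induced map $\chi\colon R_\pi\to B$ is surjective, and
\item there is an element $w\in R_\pi$, killed by a power of $p$, such that $\chi(w)\notin pB$.
\end{enumerate}
\end{definition}

\begin{remark}\label{extend}
Let $\pi\to\pi'$ be any homomorphism of finitely generated groups. A representation of $\pi'$ whose pullback to $\pi$ is vertical is itself vertical, since $\chi$ factors through $R_{\pi'}$.
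\end{remark}

\section{Torsion in skein modules}\label{sectors}

In this section, $M$ is either closed or the exterior of a knot in $S^3$. In the first case we remove an open ball from $M$, which changes neither $\Sk(M)$ nor $\pi_1(M)$.

\subsection{A connecting homomorphism}
We write $M=H_1\cup_PH_2$, where $P$ is a surface of genus $g$ with nonempty boundary, and each $H_i$ is a handlebody obtained from a collar of $P$ by attaching $2$-handles. In the closed case, we take a Heegaard surface which meets the removed ball in a disc. Then $P$ has one boundary circle and $H_i$ has genus $g$. For a knot, we take a Heegaard surface of $S^3$ which cuts the knot into one trivial arc on each side; it is obtained by tubing a bridge sphere along the knot. Then $P$ has two boundary circles and $H_i$ has genus $g+1$.

Let $\cA=\Sk(P\times[0,1])$ be the skein algebra of $P$, where the left factor of a product lies on the side of $H_1$. The modules $\cA$, $\Sk(H_1)$ and $\Sk(H_2)$ are free \cite{Prz99}. The maps $\cA\to\Sk(H_i)$ are surjective, and we denote their kernels by $I_i$. Then $I_1$ is a right ideal, $I_2$ is a left ideal, and the natural map $\phi\colon\cA\to\Sk(M)$ kills both. Since $\Sk(H_i)$ is free, we have
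\begin{equation}\label{saturated}
I_i\cap\hbar\cA=\hbar I_i.
\end{equation}

Put $\cO=\cA/\hbar\cA=\cO(\pi_1(P))$, and let $\fa_i\subset\cO$ be the image of $I_i$. By \eqref{classical} and van Kampen's theorem,
$$ \cO/\fa_i=\cO(\pi_1(H_i)),\qquad \cO/(\fa_1+\fa_2)=\cO(\pi_1(M)). $$
The ring $\cO$ carries Goldman's Poisson bracket \cite{Gol86}. We normalize it so that, for transverse loops $\alpha$ and $\gamma$,
\begin{equation}\label{goldman}
\{t_\alpha,t_\gamma\}=\sum_{x\in\alpha\cap\gamma}\varepsilon_x\big(t_{\alpha_x\gamma_x}-t_{\alpha_x^{-1}\gamma_x}\big).
\end{equation}
Here $\varepsilon_x$ is the intersection sign, and $\alpha_x,\gamma_x$ are the loops based at $x$. The algebra $\cA$ quantizes this bracket \cite{Tur91,BFK99}. Precisely, for a suitable orientation of $P$ and any lifts $\tilde f,\tilde h\in\cA$ of $f,h\in\cO$, we have
\begin{equation}\label{commutator}
\tilde f\tilde h-\tilde h\tilde f\equiv2\hbar\{f,h\}\pmod{\hbar^2\cA}.
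\end{equation}
The factor $2$ arises because switching a crossing changes a link by $\pm(A-A^{-1})(L_0-L_\infty)$, and $A-A^{-1}\equiv2\hbar$ modulo $\hbar^2$.

For $f\in\fa_1\cap\fa_2$, choose lifts $f_1\in I_1$ and $f_2\in I_2$ of $f$, and set
$$ \beta(f)=\phi\Big(\frac{f_1-f_2}{\hbar}\Big)\in\Sk(M). $$
Let $\bar\beta(f)$ be its image in $\cO(\pi_1(M))$.

\begin{proposition}\label{bockstein}
The map $\beta\colon\fa_1\cap\fa_2\to\Sk(M)$ is well defined and additive. It satisfies:
\begin{enumerate}
\item $\hbar\,\beta(f)=0$ for all $f\in\fa_1\cap\fa_2$.
\item $\beta(\fa_1\fa_2)=0$.
\item $\bar\beta(fh)=h\bar\beta(f)+2\{f,h\}$ in $\cO(\pi_1(M))$, for all $f\in\fa_1\cap\fa_2$ and $h\in\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{saturated}, a different choice of $f_i$ changes $(f_1-f_2)/\hbar$ by an element of $I_i$. So $\beta$ is well defined, hence additive, and $\hbar\beta(f)=\phi(f_1)-\phi(f_2)=0$. For (2), an element of $\fa_1\fa_2$ has a lift in $I_1I_2\subset I_1\cap I_2$, which we may take for both $f_1$ and $f_2$. For (3), the elements $f_1\tilde h\in I_1$ and $\tilde hf_2\in I_2$ lift $fh$, and
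$$ f_1\tilde h-\tilde hf_2=\tilde h(f_1-f_2)+(f_1\tilde h-\tilde hf_1). $$
We conclude by \eqref{commutator}.
\end{proof}

\subsection{Hamiltonian derivations}
Let $\rho\colon\pi_1(M)\to\SL_2(B)$ be residually irreducible. We write $R_P,R_1,R_2,R_M$ for the deformation rings of the fundamental groups of $P,H_1,H_2,M$, and $\chi$ for each of the maps to $B$ induced by $\rho$.

Let $T$ be the $B$-module of derivations $\cO\to B$ over $\chi$. We apply Lemma \ref{defring} to $B[\epsilon]/(\epsilon^2)$. It shows that $T$ is the module of continuous $W$-derivations $R_P\to B$. In particular $T$ is free, and its dual is spanned by the differentials $dt_\alpha$. It also shows that
$$ T=Z^1(\pi_1(P),\fsl_2(B))\big/\,d\,\fgl_2(B), $$
where $d$ is the coboundary map and a cocycle $\xi$ acts by $t_\alpha\mapsto\tr(\xi(\alpha)\rho(\alpha))$. So $T$ is a quotient of $H^1(P;\fsl_2(B))$. Let $T_0\subset T$ be the image of $H^1(P,\partial P;\fsl_2(B))$.

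\begin{lemma}\label{hamiltonian}\phantom{a}
\begin{enumerate}
\item The $\Lambda$-module $(T/T_0)\otimes_B\Lambda$ is generated by six elements.
\item The module $2T_0$ lies in the $B$-span of the derivations $\chi\{t_\alpha,-\}$, for $\alpha\in\pi_1(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $T/T_0$ is a subquotient of $H^1(\partial P;\fsl_2(B))$. The latter is a quotient of $B^6$, as $\partial P$ consists of at most two circles. Since $\Lambda$ is a quotient of a discrete valuation ring, this proves (1).

We compute the homology of $P$ on a wedge of circles onto which $P$ retracts. For $\alpha\in\pi_1(P)$ and a matrix $X$ commuting with $\rho(\alpha)$, let $\alpha\otimes X$ be the corresponding twisted $1$-cycle. The trace form pairs cycles with cocycles, and the cycle $\alpha\otimes\rho(\alpha)$ induces the linear form $dt_\alpha$ on $T$.

Let $\zeta$ be a $1$-cycle with coefficients in $\fsl_2(B)$. It pairs trivially with $d\,\fgl_2(B)$, so it induces a linear form $\sum_\alpha b_\alpha\,dt_\alpha$ on $T$, with $b_\alpha\in B$. The chain $\zeta-\sum_\alpha b_\alpha\,\alpha\otimes\rho(\alpha)$ is then orthogonal to every $1$-cochain with values in $\fsl_2(B)$. Hence its coefficients are scalar matrices. The equivariant map $X\mapsto2X-\tr(X)$ kills scalars, is multiplication by $2$ on $\fsl_2(B)$, and sends $X\in\SL_2(B)$ to $X-X^{-1}$. Applying it, we get
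$$ 2\zeta=\sum_\alpha b_\alpha\ \alpha\otimes\big(\rho(\alpha)-\rho(\alpha)^{-1}\big). $$
Poincar\'e duality identifies $H_1(P;\fsl_2(B))$ with $H^1(P,\partial P;\fsl_2(B))$. The class dual to $\alpha\otimes(\rho(\alpha)-\rho(\alpha)^{-1})$ acts, up to a global sign, by
$$ t_\gamma\longmapsto\sum_{x\in\alpha\cap\gamma}\varepsilon_x\tr\big((\rho(\alpha_x)-\rho(\alpha_x)^{-1})\rho(\gamma_x)\big). $$
By \eqref{goldman}, this is the derivation $\chi\{t_\alpha,-\}$, and (2) follows.
\end{proof}

\subsection{A criterion for integer torsion}

\begin{theorem}\label{criterion}
Suppose that $\rho\colon\pi_1(M)\to\SL_2(B)$ is vertical and that $\df(R_M)\ge7$. Then $\Sk(M)$ contains an infinite direct sum of copies of $\Z[A^{\pm1}]/(p^{k-2},A+1)$.
\end{theorem}

\begin{proof}
\emph{Step 1: a function in $\fa_1\cap\fa_2$ with a nonzero bracket.}
By Lemma \ref{defring}, the rings $R_P,R_1,R_2$ are power series rings over $W$. The numbers of variables are $6g-3,3g-3,3g-3$ in the closed case, and $6g,3g,3g$ for a knot. In both cases $\fa_2R_P$ is generated by $3g$ elements $y_1,\dots,y_{3g}$ which belong to a system of coordinates of $R_P$. Their images generate the kernel of $R_1\to R_M$.

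Since $\df(R_M)\ge7$, this kernel needs at most $3g-7$ generators. After reordering, it is generated by the images of the $y_l$ with $l\ge8$. We thus obtain elements
$$ y_i'=y_i-\sum_{l\ge8}r_{il}y_l\ \in\ \fa_1R_P\cap\fa_2R_P=(\fa_1\cap\fa_2)R_P\qquad(1\le i\le7), $$
where $r_{il}\in R_P$ and the equality of ideals holds by flatness. All the $y_l$ are killed by $\chi$, so $\chi(\partial y'_i/\partial y_m)=\delta_{im}$ for $i,m\le7$. The map $T\to B^7$, $D\mapsto(Dy'_i)_i$, is therefore surjective. By Lemma \ref{hamiltonian} (1), it cannot send $T_0$ into $pB^7$. Expanding $y'_i$ in terms of elements of $\fa_1\cap\fa_2$, we find $D\in T_0$ and $f\in\fa_1\cap\fa_2$ such that $Df$ is a unit of $\Lambda$. The ideals of $\Lambda$ are totally ordered, so Lemma \ref{hamiltonian} (2) provides an $\alpha$ such that
\begin{equation}\label{divides}
\chi\{f,t_\alpha\}\ \text{ divides }2\text{ in }\Lambda.
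\end{equation}

\emph{Step 2: a subgroup of bounded exponent.}
By flatness, the annihilator of $p^j$ in $R_M$ is generated by the annihilator of $p^j$ in $\cO(\pi_1(M))$. Since $\rho$ is vertical, there are $w\in\cO$ and $j\ge1$ with $p^jw\in\fa_1+\fa_2$ and $\chi(w)\in\Lambda^\times$. We have
$$ p^jwf\in(\fa_1+\fa_2)(\fa_1\cap\fa_2)\subset\fa_1\fa_2 \qquad\text{and}\qquad \chi\{wf,t_\alpha\}=\chi(w)\,\chi\{f,t_\alpha\}. $$
Replacing $f$ by $wf$, we may assume that $p^jf\in\fa_1\fa_2$, while \eqref{divides} still holds. By Proposition \ref{bockstein} (1) and (2), the subgroup $G=\beta(f\cO)$ of $\Sk(M)$ is killed by $\hbar$ and by $p^j$.

\emph{Step 3: the subgroup is large.}
By Proposition \ref{bockstein} (3) and \eqref{divides}, the element $\chi\bar\beta(ft_\alpha)-\chi(t_\alpha)\chi\bar\beta(f)$ divides $4$ in $\Lambda$. So for $f'=f$ or for $f'=ft_\alpha$, we have $\chi\bar\beta(f')\in p^e\Lambda^\times$ with $e\le2$.

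As $R_M\to B$ is surjective, some $h\in\cO$ has a nonconstant image in $\F[[u_1,u_2]]$. The powers of this image are pairwise distinct. The bracket $\{f',h^{mp^k}\}$ is divisible by $p^k$, so
$$ \chi\bar\beta(f'h^{mp^k})=\chi(h)^{mp^k}\,\chi\bar\beta(f')\qquad(m\ge0). $$
These elements remain pairwise distinct after multiplication by $p^{k-1-e}$. It follows that $p^{k-3}G$ is infinite. An abelian group of bounded exponent is a direct sum of cyclic groups, so $G$ has infinitely many summands of order at least $p^{k-2}$. Every subgroup of $G$ is a submodule on which $A$ acts by $-1$, and the theorem follows.
\end{proof}

\section{Vertical representations of knot groups}\label{secvert}

Throughout this section we fix $N\ge2$ and $k\ge3$, and $p$ ranges over the primes dividing $N$. The knots and the group elements that we choose will not depend on $p$.

\subsection{A cable knot}\label{cable}
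Choose distinct primes $a,b,c,s$, not dividing $N$, such that
$$ a\equiv b\equiv s\equiv1,\qquad c\equiv-1\pmod{12}. $$
Put $r=sab+c$, so that $12\mid r$ and $\gcd(r,s)=1$. Let $J$ be the $(a,b)$-torus knot. Its group is generated by two elements $x,y$ with $xy=\mu_J$ and by the central element $z=\mu_J^{ab}\lambda_J$, and we have $\pi_J/\langle z\rangle=\langle x,y\mid x^a,y^b\rangle$.

Let $K_0$ be the cable of $J$ which lies on $\partial E(J)$ in the class
$$ \kappa=\mu_J^r\lambda_J^s=\mu_J^cz^s. $$
Its exterior is the union of $E(J)$ and a solid torus along an annulus. If $v$ denotes the core of the solid torus, then
$$ \pi_{K_0}=\langle\pi_J,v\mid\kappa=v^s\rangle. $$
Choose $\sigma$ such that $\kappa,\sigma$ is a basis of the peripheral subgroup of $J$. Then $\mu_{K_0}^{\pm1}$ is conjugate to $\sigma v^l$ for some $l$ prime to $s$, and $\mu_{K_0}^{rs}\lambda_{K_0}$ is conjugate to $\kappa$.

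For $n$ prime to $p$, let $\zeta_n\in W$ be a primitive $n$-th root of unity. For $C\in\mathcal C$ and $\theta\in C$, the formulas
\begin{equation}\label{torusrep}
x\mapsto\begin{pmatrix}\zeta_a&1\\0&\zeta_a^{-1}\end{pmatrix},\qquad y\mapsto\begin{pmatrix}\zeta_b&0\\ \theta&\zeta_b^{-1}\end{pmatrix},\qquad z\mapsto1
\end{equation}
define a representation $\pi_J\to\SL_2(C)$. The image of $\mu_J$ is residually nonscalar, and its trace can be prescribed by the choice of $\theta$.

Take $\theta\in W$ such that this trace is $\zeta_c+\zeta_c^{-1}$. Then $\mu_J^c$ and $\kappa$ map to $1$. The reduction is irreducible, since an invariant line would give a relation $\zeta_a^{\pm1}\zeta_b^{\pm1}\zeta_c^{\pm1}=1$ in $\F$. Choose a basis of $W^2$ neither of whose vectors reduces to an eigenvector of $\mu_J$. In this basis, put
$$ v\mapsto U\begin{pmatrix}\zeta_s&0\\0&\zeta_s^{-1}\end{pmatrix}U^{-1},\qquad U=\begin{pmatrix}1&u_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\u_2&1\end{pmatrix}. $$
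We obtain a representation $\rho_0\colon\pi_{K_0}\to\SL_2(B)$. Let $R_0$ be the deformation ring of its reduction, and let $\rho^u$ be the universal deformation.

The image of $\pi_J$ spans $M_2(W)$, so the entries of $\rho_0(v)$ are $W$-linear combinations of traces. Its off-diagonal entries are unit multiples of $u_1$ and $u_2$. Hence $R_0\to B$ is surjective.

\begin{lemma}\label{eta}
There is an element $\eta$ of the commutator subgroup of $\pi_{K_0}$ such that, for every $p\mid N$:
\begin{enumerate}
\item $\rho^u(\eta)\equiv1\pmod{p^k}$.
\item For every nonzero $H\in\Z[X,Y]$, the ring $R_0/\big(p\cdot H(t_{\mu_{K_0}},t_\eta)\big)$ has Krull dimension at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\kappa$ commutes with $\mu_J$ and $v$, whose images generate the algebra $M_2(R_0)$. The element $z$ commutes with $\pi_J$. So $\rho^u(\kappa)$ and $\rho^u(z)$ are scalars, and their squares equal $1$. It follows that $\rho^u$ kills
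\begin{equation}\label{killed}
x^{2a},\qquad y^{2b},\qquad (xy)^{2c},\qquad v^{2s}.
\end{equation}
In particular $t_x,t_y,t_{xy}$ and the scalar $\rho^u(z)$ are integral over $\Z$. The span of the images of $1,x,y,xy$ over the ring that they generate contains $\rho^u(\pi_J)$. Thus $\rho^u(\pi_J)$ is finite modulo $p^k$. Let $\Gamma\subset\pi_J$ be a subgroup of finite index on which $\rho^u\equiv1\pmod{p^k}$ for all $p\mid N$.

Consider the irreducible representations $\varrho\colon\pi_J\to\SL_2(\overline\Q)$ which kill the first three elements of \eqref{killed}. Such a representation is determined up to conjugation by $\varrho(z)=\pm1$ and the traces of $x,y,xy$, so there are finitely many classes. Its image in $\PGL_2$ is a nontrivial quotient of the perfect group $\langle x,y\mid x^a,y^b,(xy)^c\rangle$, and it is not the icosahedral group since $a,b>5$. So this image is Zariski dense. Moreover $\varrho(\sigma)$ is nonscalar, because $\varrho(\kappa)=\pm1$ and $\mu_J$ normally generates $\pi_J$. The elements of $\Gamma$ whose image commutes with $\varrho(\sigma)$ therefore form a subgroup of infinite index. A group is not a finite union of subgroups of infinite index \cite{Neu54}. So there is a $\gamma\in\Gamma$ such that $\varrho(\gamma)$ and $\varrho(\sigma)$ commute for none of these $\varrho$. We put
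$$ \eta=\gamma v\gamma^{-1}v^{-1}, $$
and (1) is clear.

For (2), let $\mathfrak r$ be a prime ideal of $R_0$. Let $L$ be an algebraic closure of the fraction field of $R_0/\mathfrak r$, and let $L_0$ be the algebraic closure in $L$ of the fraction field of the image of $W$. The traces of $\pi_J$ are algebraic over the prime field. After a conjugation over $L$, we may thus assume that $\rho^u|_{\pi_J}$ is defined over the algebraic closure of the prime field. The image $V$ of $v$ has eigenvalues $\pm\zeta_s,\pm\zeta_s^{-1}$, so it lies on a two-dimensional conjugacy class $\mathcal Q$ defined over $L_0$.

Let $d\le2$ be the transcendence degree of the entries of $V$ over $L_0$. The ring $R_0/\mathfrak r$ is a quotient of a completion of the $W$-algebra generated by the traces. Hence $\dim R_0/\mathfrak r\le d$ if $p\in\mathfrak r$, and $\dim R_0/\mathfrak r\le d+1$ otherwise. It remains to show that if $p\notin\mathfrak r$ and $d=2$, then $t_{\mu_{K_0}}$ and $t_\eta$ are algebraically independent in $L$.

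In that case $V$ is the generic point of $\mathcal Q$, which is a level set of a nondegenerate quadratic form in the traceless part of $V$. As $\gamma$ and $\sigma$ have noncommuting images, $t_{\gamma v}$ and $t_{\sigma v}$ are affine functions of this traceless part with independent linear terms. They are algebraically independent because $\mathcal Q$ is not a cylinder. Now $V^l$ is nonscalar and is an $L_0$-linear combination of $V$ and $1$, so $t_{\mu_{K_0}}=t_{\sigma v^l}$ is a nonconstant affine function of $t_{\sigma v}$. Finally,
$$ t_\eta=t_{\gamma v}^2-t_\gamma t_vt_{\gamma v}+t_\gamma^2+t_v^2-2 $$
is a nonconstant polynomial in $t_{\gamma v}$ over $L_0$. This proves (2).
\end{proof}

\subsection{Twisting along an unknot}
Represent $\eta$ by a knot $O\subset E(K_0)$. After changing crossings of $O$ with itself, we may assume that $O$ is unknotted in $S^3$. For an integer $q$, the surgery on $O$ which kills $\mu_O\lambda_O^q$ gives back $S^3$, and turns $K_0$ into a knot $K_q$. The linking number of $O$ and $K_0$ is zero, so the meridian and the preferred longitude of $K_0$ become those of $K_q$.

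Let $E$ be the exterior of $K_0\cup O$. By Lemma \ref{eta} (1), the pullback of $\rho_0$ to $\pi_1(E)$ kills $\mu_O$ and $\lambda_O$. It therefore induces a representation $\rho_q\colon\pi_{K_q}\to\SL_2(B)$, which satisfies
\begin{equation}\label{slope}
\rho_q(\lambda_{K_q})=\rho_q(\mu_{K_q})^{-rs}.
\end{equation}

The next lemma is the standard fact behind the $A$-polynomial of \cite{CCGLS94}, in the case of two boundary tori.

\begin{lemma}\label{relation}
There is a nonzero $F\in\Z[X,Y,Z]$ such that $F(t_{\mu_{K_0}},t_{\lambda_O},t_{\mu_O})=0$ for every $\SL_2$-representation of $\pi_1(E)$ over a field of characteristic zero.
\end{lemma}

\begin{proof}
It suffices to show that the three traces are algebraically dependent on each irreducible component of the complex representation variety. This is clear if one of them is constant. Otherwise, at a general point, each boundary torus has noncentral diagonalizable holonomy. Then $H^1(\partial E;\fsl_2(\C))$ has dimension $4$, and by Poincar\'e duality the image of $H^1(E;\fsl_2(\C))$ in it has dimension $2$. The differentials of the three traces factor through this image, so they are linearly dependent.
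\end{proof}

\begin{theorem}\label{existence}
If $q$ is a sufficiently large power of $N$, then $\rho_q$ is vertical for every $p\mid N$.
\end{theorem}

\begin{proof}
Fix $p$. Conditions (1) and (2) of Definition \ref{vertical} hold, because $\rho_q$ and $\rho_0$ have the same image. Let $R_q$ be the deformation ring of $\pi_{K_q}$. We claim that $\dim R_q\le2$. Granting this, the kernel of the surjection $R_q\to\F[[u_1,u_2]]$ is a minimal prime which contains $p$. So $p$ is nilpotent in the localization at this prime, which is condition (3).

Let $(R_E,\fm)$ be the deformation ring of $\pi_1(E)$, and let $\mu,\lambda\in\SL_2(R_E)$ be the universal images of $\mu_O,\lambda_O$. Let $\mathfrak i_0$ and $\mathfrak i_q$ be the ideals generated by the entries of $\mu-1$ and of $\mu\lambda^q-1$. Then $R_0=R_E/\mathfrak i_0$ and $R_q=R_E/\mathfrak i_q$.

We first work modulo $p^k$. By Lemma \ref{eta} (1), the entries of $\lambda-1$ lie in $\mathfrak i_0$. Since $p\mid q$, those of $\lambda^q-1$ lie in $\fm\mathfrak i_0$. So $\mu\lambda^q-1\equiv\mu-1$ modulo $\fm\mathfrak i_0$, and Nakayama's lemma gives
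\begin{equation}\label{samefibre}
\mathfrak i_q+p^kR_E=\mathfrak i_0+p^kR_E.
\end{equation}
In particular, the following congruences hold over $R_q$:
\begin{equation}\label{congruences}
\lambda\equiv1\pmod{p^k},\qquad \mu=\lambda^{-q}\equiv1\pmod q.
\end{equation}

Write the polynomial of Lemma \ref{relation} as $F=(Z-2)^nF_1$ with $F_1(X,Y,2)\neq0$, and put
$$ h=(t_{\lambda_O}-2)\,F_1(t_{\mu_{K_0}},t_{\lambda_O},2)\in R_E. $$
The image of $t_{\lambda_O}$ in $R_0$ is $t_\eta$. By Lemma \ref{eta} (2), there are $g_1,g_2\in\fm$ such that $R_0/(ph,g_1,g_2)$ is Artinian. This ring is killed by some power $p^e$. None of these choices depends on $q$, and we now assume that $p^{e+1}\mid q$.

Let $C=R_q/(g_1,g_2)$. By \eqref{samefibre}, the ring $C/pC$ is Artinian, so $C$ is finite over $W$. Suppose that $C$ is not Artinian. Then there is a $W$-algebra map $\psi\colon C\to W'$, where $W'$ is the ring of integers of a finite extension of $W[1/p]$. We check that $\psi(h)\in qW'$.
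\begin{itemize}
\item If $\psi(t_{\mu_O})\ne2$, then $\psi$ kills $F_1(t_{\mu_{K_0}},t_{\lambda_O},t_{\mu_O})$. Since $\psi(t_{\mu_O})\equiv2\pmod q$ by \eqref{congruences}, we get $\psi(h)\in qW'$.
\item If $\psi(t_{\mu_O})=2$, then the eigenvalues of $\psi(\lambda)$ are $q$-th roots of unity. They are congruent to $1$ modulo $p^k$ with $k\ge2$, so they equal $1$. Then $\psi(h)=0$.
\end{itemize}
By \eqref{congruences}, the map $R_E\to W'/qW'$ thus factors through $R_0/(h,g_1,g_2)$. Hence $p^e\in qW'$, which is absurd. So $C$ is Artinian, and $\dim R_q\le2$ as claimed.
\end{proof}

\section{Hyperbolic knots and homology spheres}\label{sechyp}

\subsection{Raising the deficiency}
Let $K\subset S^3$ be a knot, and let $\rho\colon\pi_K\to\SL_2(B)$ be residually irreducible. The meridian normally generates $\pi_K$, so $\rho(\mu_K)$ is residually nonscalar. It is therefore conjugate under $\GL_2(B)$ to its companion matrix.

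\begin{lemma}\label{trefoil}
Let $K'$ be the connected sum of $K$ with a trefoil. Then $\rho$ extends to $\pi_{K'}$ in such a way that
$$ \df(R_{\pi_{K'}})\ge\df(R_{\pi_K})+1\qquad\text{and}\qquad\rho(\lambda_{K'})=-\rho(\lambda_K)\rho(\mu_K)^{\pm6}, $$
where the sign of the exponent is determined by the handedness of the trefoil.
\end{lemma}

\begin{proof}
Write $\mu=\mu_K$. We have $\pi_{K'}=\langle\pi_K,\nu\mid\mu\nu\mu=\nu\mu\nu\rangle$ and $\lambda_{K'}=\lambda_K\big((\mu\nu)^{3}\mu^{-6}\big)^{\mp1}$. For matrices $X,Y$ in $\SL_2$ of any commutative ring, the Cayley--Hamilton theorem gives
$$ XYX-YXY=(\tr(XY)-1)(X-Y)+(\tr X-\tr Y). $$
If an off-diagonal entry of $X-Y$ is a unit, the braid relation is thus equivalent to the two equations $\tr(XY)=1$ and $\tr X=\tr Y$.

We may assume that $\rho(\mu)=\left(\begin{smallmatrix}\tau&-1\\1&0\end{smallmatrix}\right)$. For $p$ odd and for $p=2$ respectively, we put
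$$ \rho(\nu)=\begin{pmatrix}i&1\\ \tau i&\tau-i\end{pmatrix},\qquad \rho(\nu)=\begin{pmatrix}0&\omega\\ \omega-1&\tau\end{pmatrix}, $$
where $i,\omega\in W$ satisfy $i^2=-1$ and $\omega^2-\omega+1=0$. The two equations hold, and the upper right entry of $\rho(\mu)-\rho(\nu)$ is a unit. So $\rho$ extends. Since $\tr\rho(\mu\nu)=1$, we have $\rho(\mu\nu)^3=-1$, which gives the formula for the longitude.

A deformation of $\bar\rho|_{\pi_K}$ has only scalar automorphisms. The deformation ring of the free product $\pi_K*\langle\nu\rangle$ is therefore a power series ring in three variables over $R_{\pi_K}$. The ring $R_{\pi_{K'}}$ is its quotient by the two equations, and the inequality follows.
\end{proof}

\subsection{Proof of the main theorem}
We use the following result of Kawauchi. The existence of hyperbolic imitations is \cite[Theorem 1.1]{Kaw89b}, and the assertion about fundamental groups holds for all imitation maps \cite{Kaw89a}.

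\begin{theorem}[Kawauchi]\label{kawauchi}
Let $K$ be a knot in an integral homology sphere $\Sigma$. There are a knot $K^*\subset\Sigma$ with hyperbolic exterior and a map $E(K^*)\to E(K)$ which restricts to a homeomorphism of the boundaries and induces a surjection $\pi_{K^*}\to\pi_K$ with perfect kernel.
\end{theorem}

\begin{theorem}\label{main}
Let $N\ge2$. There is a hyperbolic knot exterior $M\subset S^3$, and also a closed hyperbolic integral homology sphere $M$, such that $\Sk(M)$ contains an infinite direct sum of copies of $\Z[A^{\pm1}]/(N,A+1)$.
\end{theorem}

\begin{proof}
Choose $k\ge3$ such that $N$ divides $\prod_{p\mid N}p^{k-2}$. By Theorem \ref{criterion} and the Chinese remainder theorem, it suffices to find $M$ such that, for every $p\mid N$, the group $\pi_1(M)$ has a vertical representation with $\df(R_M)\ge7$.

We start from the knot $K_q$ of Theorem \ref{existence}. In \eqref{torusrep}, choose $\theta\in B$ such that the image of $\mu_J$ has the same trace as $\rho_q(\mu_{K_q})$. These two matrices are residually nonscalar, hence conjugate. So $\rho_q$ extends to the group of $K_q\#J$. By \eqref{slope}, the extension sends the longitude to the image of the meridian raised to the power $-(rs+ab)$. The congruences of Section \ref{cable} give $rs+ab=1+12n$ for some $n\ge0$.

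Let $K$ be the connected sum of $K_q\#J$ with $2n+m$ trefoils for which the exponent in Lemma \ref{trefoil} is $+6$, and with $m$ trefoils of the other handedness. For each $p$ we obtain a representation $\rho\colon\pi_K\to\SL_2(B)$, which is vertical by Remark \ref{extend}. It satisfies $\rho(\mu_K\lambda_K)=1$. For $m$ large, we also have $\df(R_{\pi_K})\ge11$ for all $p\mid N$.

Apply Theorem \ref{kawauchi} to $K\subset S^3$. By Lemma \ref{defring} (2), the deformation rings of $\pi_{K^*}$ and $\pi_K$ agree. Thus $M=E(K^*)$ is the required knot exterior.

Now let $\Sigma$ be the homology sphere obtained by the surgery on $K$ which kills $\mu_K\lambda_K$. Then $\rho$ factors through $\pi_1(\Sigma)$ and remains vertical. The ring $R_{\pi_1(\Sigma)}$ is the quotient of $R_{\pi_K}$ by the four entries of a matrix, so its deficiency is at least $7$. Apply Theorem \ref{kawauchi} to a trivial knot $L$ contained in a ball of $\Sigma$. Every filling of $E(L)$ with slope $1/j$ is $\Sigma$. For large $j$, the corresponding filling $M$ of $E(L^*)$ is hyperbolic by Thurston's Dehn surgery theorem \cite{Thu79}. The map $\pi_1(M)\to\pi_1(\Sigma)$ is surjective. Its kernel is the image of the kernel of $\pi_{L^*}\to\pi_L$, so it is perfect. Hence $M$ is a homology sphere, and by Lemma \ref{defring} (2) it has the same deformation rings as $\Sigma$.
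\end{proof}

\begin{remark}
A spin structure on $M$ induces an additive automorphism of $\Sk(M)$ which exchanges the actions of $A$ and $-A$ \cite{Bar99}. The same manifolds therefore satisfy Theorem \ref{main} with $A-1$ in place of $A+1$.
\end{remark}

\begin{remark}
The torsion that we construct disappears when $A^2-1$ is inverted. In particular, our method does not decide whether the dimension of the skein module of a closed manifold over $\F_p(A)$ can exceed its dimension over $\Q(A)$.
\end{remark}

\end{document}
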